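\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{tikz,hyperref}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{lemma}[thm]{Lemma}
 \newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mbT}{\mathbb{T}}
\newcommand{\mbE}{\mathbb{E}}
\newcommand{\clH}{\mathcal{H}}
\newcommand{\clK}{\mathcal{K}}
\newcommand{\clD}{\mathcal{D}}
\newcommand{\clI}{\mathcal{I}}
\newcommand{\clL}{\mathcal{L}}
\newcommand{\clN}{\mathcal{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ind}{\operatorname{ind}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\scal}[1]{\left\langle #1 \right\rangle}
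\newcommand{\mus}{\mu^{(s)}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Completeness of scattering by a random surface]
{Coupling resonances and completeness of scattering by a random surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Schr\"odinger operator whose potential is concentrated near a subspace can have
surface states, which are missed by the wave operators.
We prove that for a random potential there are almost surely no such states inside the
spectrum of the free operator, so that asymptotic completeness holds there.
The result is valid in every dimension and at every disorder, both for the alloy-type
model in the continuum and for the lattice model of Jak\v si\'c and Last.
On the lattice, completeness on the absolutely continuous subspace holds for every
non-degenerate distribution, including the Bernoulli one.
The proof rests on a study of the scattering matrix of a single site
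as a meromorphic function of the coupling constant of that site.
\end{abstract}

\maketitle

\section{Introduction}
Let $\nu\geq 1,$ let $\omega=(\omega_n)_{n\in\mbZ^\nu}$ be a stationary family of real
random variables, and let $H_\omega=H_0+V_\omega$ be one of the following two operators.
\begin{enumerate}
\item[(C)] The Hilbert space is $\clH=L_2(\mbR^\nu\times\mbR^m)$ with $m\geq1,$
the free operator is $H_0=-\Delta,$ and
\[
  V_\omega(x,y)=\sum_{n\in\mbZ^\nu}\omega_n\,u(x-n,y).
\]
Here $u\geq0$ is a bounded compactly supported function which is not a.e.\ zero, and the
$\omega_n$ are bounded by a non-random constant.
\item[(L)] The Hilbert space is $\clH=\ell_2(\mbZ^\nu\times\{0,1,2,\ldots\}),$
the free operator is given by $(H_0\psi)(p)=\sum_{|q-p|=1}\psi(q),$ and
$V_\omega(x,y)=\omega_x\delta_{y,0}.$ The $\omega_n$ need not be bounded.
\end{enumerate}
We write $\Sigma$ for the spectrum of $H_0,$ which is $[0,\infty)$ in case~(C) and
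$[-2\nu-2,2\nu+2]$ in case~(L). The spectral measure of a self-adjoint operator $H$ is
denoted by $E_H,$ its absolutely continuous (a.c.) and singular parts by $E_H^{(a)}$ and
$E^{(s)}_H,$ and its resolvent by $R_z(H)=(H-z)^{-1}.$
Finally, $\rho_\omega$ is the conditional distribution of $\omega_0$ given
$(\omega_n)_{n\neq0}.$ For independent $\omega_n$ it is just their common distribution.

A free particle leaves the neighbourhood of the surface $y=0,$ and so the wave operators
\[
  W_\pm(H_\omega,H_0)=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_\omega}e^{-itH_0}
\]
exist for every $\omega$ \cite{DS78,JL00a,HK00}. Their ranges lie in
$E^{(a)}_{H_\omega}(\Sigma)\clH.$ Vectors orthogonal to these ranges are called
\emph{surface states}; see \cite{DS78,JL01,BM23} for descriptions in terms of the dynamics.
Surface states with energies outside $\Sigma$ are a normal occurrence, and in several regimes
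they are known to be localised \cite{JM99,BS03}.
They can also have energies inside $\Sigma.$ For instance, if the potential is
a function $v(y)$ and $-\Delta_y+v$ has an eigenvalue $e<0,$ then the corresponding guided
waves are surface states whose a.c.\ spectrum is $[e,\infty).$ On the lattice
the same thing happens for $\omega_n\equiv 2.$

The basic question about these models is whether surface states embedded in $\Sigma$
survive disorder. It was taken up by Jak\v si\'c and Last for the model~(L).
They proved in~\cite{JL00a} that for independent $\omega_n$ with densities the spectrum in
$\Sigma$ is almost surely purely a.c. This does not exclude guided waves. In~\cite{JL01}
they excluded them for $\nu=1$ and for disorder which is either small enough or large enough,
by means of Aizenman--Molchanov estimates.
Criteria for completeness in terms of the decay of the Green function along the surface are given
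in~\cite{JL03}, and the explicitly solvable surface Maryland model is treated in~\cite{JM00}.
To our knowledge the question has remained open for intermediate disorder, for $\nu\geq2,$
and in the continuum.

The usual methods for proving completeness do not apply to the pair $H_\omega,H_0,$ because
$V_\omega$ is not relatively compact. They do apply to the path
$H_r=H+rF^*JF$ obtained from $H=H_\omega$ by a local change of the potential.
For such a path the sandwiched resolvent $T_z=FR_z(H)F^*$ is compact and has a norm limit
$T_{\lambda+i0}$ for a.e.~$\lambda.$ The scattering matrix of the pair $H_r,H$
is then a meromorphic function of~$r,$ built from $(1+rT_{\lambda+i0}J)^{-1}.$
The poles of the latter function are called \emph{resonance points}, or coupling resonances.
Azamov and Daniels~\cite{AD15} proved the equality
\begin{equation}\label{F: AD}
  -\mus(\lambda;H_1,H)=\sum_{r_\lambda\in[0,1]}\ind_{res}(\lambda;H_{r_\lambda},F^*JF),
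\end{equation}
in which the singular $\mu$-invariant on the left is a winding number of eigenvalues of the
scattering matrix, and the sum on the right runs over real resonance points.
For perturbations of trace class type the sum is the singular spectral shift function
\cite{Aza11,AD16}, which measures the flow of singular spectrum through~$\lambda.$
Thus real resonance points detect embedded singular spectrum.
We will see that the non-real ones can be used to detect embedded surface states with
a.c.\ spectrum, and we will use this to answer the question above.

\begin{thm}\label{T: main}
Let $H_\omega$ be the operator $\mathrm{(C)}$ or $\mathrm{(L)}.$
\begin{enumerate}
\item[(a)] Suppose that almost surely the support of $\rho_\omega$ is infinite in case
$\mathrm{(C)},$ and contains at least two points in case $\mathrm{(L)}.$ Then almost surely
\[
  \ran W_+(H_\omega,H_0)=\ran W_-(H_\omega,H_0)=E^{(a)}_{H_\omega}(\Sigma)\clH.
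\]
\item[(b)] Suppose that almost surely $\rho_\omega$ is absolutely continuous. Then almost surely
$E^{(s)}_{H_\omega}(\Sigma)=0,$ and therefore
\[
  \ran W_\pm(H_\omega,H_0)=E_{H_\omega}(\Sigma)\clH.
\]
\end{enumerate}
\end{thm}

In the situation of~(b), every state with energy in $\Sigma$ moves freely as $t\to\pm\infty.$
There is no condition on the dimension or on the strength of the disorder.
The theorem covers the following examples with independent identically distributed $\omega_n$:
\begin{itemize}
\item The model (L) with any distribution having a density, such as the uniform, Gaussian
or Cauchy distribution. Both parts apply. The absence of singular spectrum is here the result
of~\cite{JL00a}.
\item The model (L) with a Bernoulli distribution. Part~(a) applies.
\item The model (C) with any compactly supported distribution having a density.
Both parts apply. In particular, arbitrarily weak disorder on top of a periodic waveguide destroys
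all of its guided waves at positive energies.
\end{itemize}
We do not exclude singular spectrum in $\Sigma$ when $\rho_\omega$ is singular, and we do not treat
distributions with finite support in the continuum.

Two steps of the proof hold more generally. For every stationary surface potential, periodic
and quasi-periodic ones included, the two wave operators have the same range
(Proposition~\ref{P: equal ranges}). For every deterministic surface potential and every local
perturbation of it, there are no real resonance points for a.e.\ $\lambda\in\Sigma,$ so that both
sides of~\eqref{F: AD} vanish (Corollary~\ref{C: no real}).

The first of these statements is closely related to the Kato--Rosenblum theorem in semifinite
von Neumann algebras of Li, Shen, Shi and Wang~\cite{LSSW18}. We prove it directly, by carrying out
Pearson's argument~\cite{Pea78} in expectation. The idea of drawing global conclusions about the
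spectrum of a random operator from the variation of a single coupling constant is taken from
\cite{JL00a,JL00b}. Coupling resonances have been studied on non-tangential
neighbourhoods of subsets of the real axis in~\cite{Aza21}.

\section{Sketch of proof}
There are three steps. The first is that a stationary surface cannot capture a wave which
arrives from the bulk. The surface has room for only finitely many states per unit area in
a bounded energy interval, whereas the wave can be sent in at any place and at any time.
It follows that $\ran W_+=\ran W_-.$ The a.c.\ subspace of $H_\omega$ thus splits into a
bulk part and a surface part, and the splitting is the same in the past and in the future.

For the second step we replace $\omega_0$ by $\omega_0+r,$ as in Fig.~\ref{Fig: site}.
If the new value is typical for $\rho_\omega,$ then the new configuration is again typical, so
the first step applies to it as well. Hence the modified site cannot scatter a bulk wave into a
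surface wave. Its scattering matrix has the form
\[
  S(\lambda;H_r,H)=1-2\pi i r\,Z(1+rT_{\lambda+i0})^{-1}Z^*,
\]
where $Z$ sends a source placed at the site to its component at energy~$\lambda.$
Split $Z$ into its bulk and surface parts $Z_b$ and $Z_s.$ Then the meromorphic function
$r\mapsto Z_s(1+rT_{\lambda+i0})^{-1}Z_b^*$ has too many zeros, and it vanishes identically.

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}
\fill[gray!20] (-5,-0.2) rectangle (5,0.2);
\foreach \x in {-4,-3,-2,-1,0,1,2,3,4} \draw[fill] (\x,0) circle (0.04);
\draw (0,0) circle (0.16);
\node [below] at (0,-0.25) {\small $\omega_0+r$};
\node [right] at (5,0) {\small $y=0$};
\draw[thick,->] (-2.2,1.8) -- (-0.25,0.25);
\draw[thick,->] (0.25,0.25) -- (2.2,1.8);
\node [above] at (-2.2,1.8) {\small bulk};
\node [above] at (2.2,1.8) {\small bulk};
\draw[thick,dashed,->] (0.9,0.35) -- (3.8,0.35);
\node [above] at (3.2,0.35) {\small surface};
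\end{tikzpicture}
\end{center}
\caption{For a typical change of one coupling constant the dashed transition is forbidden.}
\label{Fig: site}
\end{figure}

The third step is deterministic and shows that this is possible only if $Z_s=0.$
To each resonance point there corresponds a solution of the Schr\"odinger equation, and we prove that
this solution radiates into the bulk. At complex energies the solution decays
exponentially along the surface, and the claim follows from unique continuation.
The Luzin--Privalov theorem carries it over to almost every real energy.
So all resonance points belong to the bulk block of the scattering matrix, and the surface block
has no poles. A theorem of Krein on Volterra operators then shows that the surface block is trivial.
Hence the a.c.\ surface states vanish at every site, which proves~(a).

The solution corresponding to a real resonance point cannot radiate. Therefore there are no real
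resonance points, and (b) follows by spectral averaging.

\section{Proof of Theorem \ref{T: main}}
Inner products are linear in the second argument, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.
By a \emph{surface potential} we mean, in case~(C), a bounded real function which vanishes for $|y|>R$
for some~$R.$ In case~(L) we mean any real function which vanishes for $y>0,$ and we put $R=1.$
Let $\Pi$ be the projection onto functions supported in $\{|y|\leq R\}.$
For a surface potential $V$ we write $H=H_0+V,$ $R_z=R_z(H)$ and $W_\pm=W_\pm(H,H_0).$

In case (C) put $\clI=1$ and $B=V.$ In case (L) let $\clI$ be the projection onto functions
supported in $\{y\geq1\}$ and put $B=H_0\clI-\clI H_0.$ In both cases $B$ is bounded, and
\[
  H\clI-\clI H_0=B=\Pi B\Pi,\qquad 1-\clI=(1-\clI)\Pi.
\]

In case (C) let $\clD$ consist of the functions whose Fourier transform $\hat\psi(\xi,\eta)$ belongs
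to $C_c^\infty(\mbR^\nu\times(\mbR^m\setminus\{0\})).$ In case (L) we expand in the eigenfunctions
$e^{i\xi\cdot x}\sin\kappa(y+1)$ of $H_0,$ whose energy is $e(\xi)+2\cos\kappa$ with
$e(\xi)=2\sum_j\cos\xi_j,$ and we let $\clD$ consist of the functions whose transform belongs to
$C_c^\infty(\mbT^\nu\times(0,\pi)).$
The set $\clD$ is dense. For $\psi\in\clD,$ integration by parts in the transverse momentum gives
$\|\Pi e^{-itH_0}\psi\|=O(|t|^{-2}).$ By Cook's argument $W_\pm$ exist, and
\begin{equation}\label{F: Cook}
  W_-\psi=\clI\psi-i\int_0^\infty e^{-itH}Be^{itH_0}\psi\,dt,\qquad\psi\in\clD.
\end{equation}

We will use the following local bound, which is trivial in case (L); for case (C) see
\cite[Section~B.9]{Sim82}. If $f$ is a bounded function with compact support and $b\in\mbR,$ then
\begin{equation}\label{F: local bound}
  fE_H((-\infty,b])\ \text{ is trace class and }\ \|fE_H((-\infty,b])\|_2\leq C,
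\end{equation}
where $C$ depends only on $f,$ $b$ and, in case (C), a bound for $\|V\|_\infty.$

Let $(U_n\psi)(x,y)=\psi(x-n,y)$ and $(\tau_n\omega)_j=\omega_{j+n}.$ A weakly measurable family
$Y_\omega$ of bounded operators is called \emph{covariant} if $U_n^*Y_\omega U_n=Y_{\tau_n\omega}$ for
all $n\in\mbZ^\nu.$ Products, adjoints and strong limits of covariant families are covariant. In particular
this applies to bounded functions of $H_0$ and of $H_\omega,$ to $B,$ and to $W_\pm.$
Let $Q$ be the projection onto functions supported in $\{x\in[0,1)^\nu\}.$
The first lemma is a covariant form of Rosenblum's lemma.

\begin{lemma}\label{L: Rosenblum}
For each $\psi\in\clD$ there is a constant $C_\psi$ such that for every covariant family $Y$
\[
  \mbE\int_\mbR\|Ye^{-itH_0}\psi\|^2\,dt\leq C_\psi\,\mbE\,\|QY\|_2^2.
\]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{F: Bessel}
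  \sum_{n\in\mbZ^\nu}\int_\mbR\big|\scal{f,U_ne^{-itH_0}\psi}\big|^2\,dt\leq C_\psi\|f\|^2,
  \qquad f\in\clH.
\end{equation}
By a partition of unity we may assume that on the support of $\hat\psi$ the variable $\xi$ stays in a cube
of side less than $2\pi.$ In case (C), passing to polar coordinates in $\eta,$ we get
\[
  \scal{f,U_ne^{-itH_0}\psi}=\iint e^{-in\cdot\xi-it\lambda}q(\xi,\lambda)\,d\xi\,d\lambda,
  \quad
  q(\xi,\lambda)=\frac{\kappa^{m-2}}2\int_{S^{m-1}}\big(\overline{\hat f}\hat\psi\big)(\xi,\kappa\theta)\,d\theta,
\]
where $\kappa=(\lambda-|\xi|^2)^{1/2}$ and $S^0=\{\pm1\}.$ On the support of $\hat\psi$ the number $\kappa$ is
bounded and bounded away from zero, so $\|q\|_{L_2}\leq C\|f\|.$ Now \eqref{F: Bessel} follows from
Parseval's identity. In case (L) the argument is the same with $\lambda=e(\xi)+2\cos\kappa.$

Let $(e_j)$ be an orthonormal basis of $Q\clH.$ Then $(U_ne_j)$ is an orthonormal basis of $\clH.$
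By covariance and stationarity,
\[
  \mbE\,\|Ye^{-itH_0}\psi\|^2
  =\mbE\sum_{j,n}\big|\scal{e_j,Y_{\tau_n\omega}U_n^*e^{-itH_0}\psi}\big|^2
  =\mbE\sum_{j,n}\big|\scal{Y_\omega^*e_j,U_{-n}e^{-itH_0}\psi}\big|^2.
\]
It remains to integrate in $t,$ apply \eqref{F: Bessel} and note that
$\sum_j\|Y^*e_j\|^2=\|QY\|_2^2.$
\end{proof}

The next proposition makes no assumption on $\rho_\omega.$ Its proof uses only that
$V_\omega$ is a covariant surface potential, uniformly bounded in case~(C).

\begin{prop}\label{P: equal ranges}
Almost surely $\ran W_+(H_\omega,H_0)=\ran W_-(H_\omega,H_0).$
\end{prop}
\begin{proof}
Fix $\psi\in\clD,$ write $H=H_\omega,$ and put $f_t=e^{-itH}W_-\psi=W_-e^{-itH_0}\psi.$
We will show that $f_0\in\ran W_+$ almost surely. Letting $\psi$ run through a countable dense subset
of $\clD$ then gives $\ran W_-\subset\ran W_+,$ and the opposite inclusion is proved in the same way.

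Take $b$ above the spectral support of $\psi,$ and larger than $2\nu+2.$ Lemma~\ref{L: Rosenblum} with
$Y=\Pi E_H((-\infty,b])W_-,$ together with \eqref{F: local bound}, gives
\begin{equation}\label{F: sojourn}
  \mbE\int_\mbR\|\Pi f_t\|^2\,dt<\infty.
\end{equation}
The function $t\mapsto f_t$ is uniformly continuous, so almost surely $\Pi f_t\to0$ as $t\to\infty.$

Put $G=E_{H_0}((-\infty,b])$ and $\Omega(t)=e^{itH_0}G\clI e^{-itH}.$ Then
\begin{equation}\label{F: derivative}
  \frac d{dt}\Omega(t)f_0=-ie^{itH_0}GB^*\Pi f_t.
\end{equation}
Fix $s<t,$ put $D=\Omega(t)-\Omega(s),$ and for $a\geq0$ consider the vector
\[
  h(a)=\Omega(t+a)f_0-\Omega(s+a)f_0=e^{iaH_0}DW_-e^{-iaH_0}\psi.
\]
By \eqref{F: derivative}, almost surely $h(a)\to0$ as $a\to\infty.$ Using \eqref{F: derivative} for $h'(a)$
and the last expression for $h(a),$ we obtain
\[
  \Big|\frac d{da}\|h(a)\|^2\Big|
  \leq2\sum_{\tau\in\{s,t\}}\|Y_\tau e^{-iaH_0}\psi\|\,\|\Pi f_{\tau+a}\|,
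  \qquad Y_\tau=BGe^{-i\tau H_0}DW_-.
\]
The families $Y_\tau$ are covariant, and $\|QY_\tau\|_2\leq2\|QBG\|_2.$ By \eqref{F: local bound} the right
hand side is bounded independently of $\omega,$ $s$ and $t.$
Integrating in $a$ and using the Schwarz inequality and Lemma~\ref{L: Rosenblum}, we get
\[
  \mbE\,\|\Omega(t)f_0-\Omega(s)f_0\|^2
  \leq C_{\psi,b}\Big(\mbE\int_s^\infty\|\Pi f_a\|^2\,da\Big)^{1/2}.
\]
By \eqref{F: sojourn}, $\Omega(t)f_0$ converges in mean square as $t\to+\infty.$

Next,
\[
  \|e^{itH_0}e^{-itH}f_0-\Omega(t)f_0\|\leq\|(1-G)f_t\|+\|\Pi f_t\|.
\]
The second term tends to zero in mean square. The first is zero in case (L), and in case (C) it is
at most $b^{-1}(\|H_0\psi\|+\|V_\omega\|_\infty\|\psi\|).$ As $b$ can be arbitrarily large,
$e^{itH_0}e^{-itH}f_0$ converges in mean square. Along some sequence $t_j\to+\infty$ it therefore
converges almost surely to a vector $f_+.$ Then
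$f_0=\lim_je^{it_jH}e^{-it_jH_0}f_+=W_+f_+.$
\end{proof}

From here until the end of Proposition~\ref{P: observability}, $V$ is an arbitrary fixed surface
potential. In case (C) let $v$ be a bounded real function with compact support, which we may assume to lie
in $\{|y|\leq R\},$ and put $\clK=\clH,$ $F=|v|^{1/2}$ and $J=\sgn v.$
In case (L) put $\clK=\mbC,$ $F\psi=\psi(0,0)$ and $J=1.$ Let $T_z=FR_zF^*.$

We represent the a.c.\ part of $H$ as multiplication by $\lambda$ in a direct integral
$\int^\oplus\mathfrak h_\lambda\,d\lambda.$ By \eqref{F: local bound} there are Hilbert--Schmidt operators
$Z(\lambda)\colon\clK\to\mathfrak h_\lambda,$ with $\|Z(\lambda)\|_2^2$ locally integrable, such that
the a.c.\ component of $F^*f$ is represented by the function $Z(\lambda)f.$
The projection $P_b$ onto $\ran W_-$ commutes with $H$ and obeys $P_b\leq E_H^{(a)}(\Sigma).$ It
therefore acts as multiplication by a family of projections $P_b(\lambda).$ Put
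\[
  Z_b(\lambda)=P_b(\lambda)Z(\lambda),\qquad Z_s(\lambda)=(1-P_b(\lambda))Z(\lambda).
\]
The following lemma collects standard facts of trace class scattering theory.

\begin{lemma}\label{L: standard}
$\mathrm{(i)}$ For a.e.\ $\lambda$ the compact operator $T_z$ has a non-tangential norm limit
$T_{\lambda+i0}$ from the upper half-plane. This limit is the sum of a non-negative compact operator and
a trace class operator, and $\Im T_{\lambda+i0}=\pi Z(\lambda)^*Z(\lambda).$

$\mathrm{(ii)}$ For each real $r$ the wave operators $W_\pm(H+rF^*F,H)$ exist and are complete, and for
a.e.\ $\lambda$ the corresponding scattering matrix is
\begin{equation}\label{F: stationary formula}
  S(\lambda;H+rF^*F,H)=1-2\pi ir\,Z(\lambda)(1+rT_{\lambda+i0})^{-1}Z(\lambda)^*.
\end{equation}
\end{lemma}
\begin{proof}
Let $\lambda<b$ and $E=E_H((-\infty,b]).$ The function $FR_z(1-E)F^*$ is holomorphic near $\lambda$ and
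non-negative at $z=\lambda.$ Its values lie in the Schatten class of any order $p>\nu+m$ in case (C), and are
scalars in case (L). By \eqref{F: local bound} we can write $FE=C_1C_2$ with Hilbert--Schmidt factors. Then
\[
  FR_zEF^*=C_1(C_2R_zC_2^*)C_1^*.
\]
By the Birman--Entina theorem \cite[Section~6.1]{Yaf92} the middle factor has non-tangential limits in the
Hilbert--Schmidt norm a.e., so the product converges in the trace norm.
The formula for $\Im T_{\lambda+i0}$ is Fatou's theorem. This proves (i).
We have also verified the hypotheses of the stationary theory, in the form which requires non-tangential boundary
values of $T_z$ in a Schatten class. It gives (ii); see \cite[Chapter~5 and Section~6.4]{Yaf92}.
\end{proof}

We now construct bulk waves which depend holomorphically on the energy.
Each interior point of $\Sigma$ lies in a bounded open interval $\Lambda$ for which there is an open ball $O$ of
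momenta $\xi$ such that on the closure of $\Lambda\times O$ we have $\lambda-|\xi|^2>0$ in case (C), and
$|\lambda-e(\xi)|<2$ in case (L). Fix such $\Lambda$ and $O.$ For $\Re z\in\Lambda,$ $\chi\in C_c^\infty(O)$
and $Y\in C^\infty(S^{m-1})$ define, in cases (C) and (L) respectively,
\begin{align*}
  \phi(z)(x,y)&=\int_O\int_{S^{m-1}}e^{i\xi\cdot x+i\kappa\theta\cdot y}\chi(\xi)Y(\theta)\,d\theta\,d\xi,
  &\kappa&=\sqrt{z-|\xi|^2},\\
  \phi(z)(x,y)&=\int_Oe^{i\xi\cdot x}\sin\big(\kappa(y+1)\big)\chi(\xi)\,d\xi,
  &\kappa&=\arccos\frac{z-e(\xi)}2,
\end{align*}
with the principal branches. The function $\phi(z)$ solves $(H_0-z)\phi=0,$ and $\Pi\phi(z)$ is a
holomorphic $\clH$-valued function. For $\Im z>0$ put
\[
  k(z)=F\clI\phi(z)-FR_zB\phi(z)\in\clK.
\]
We let $\chi$ and $Y$ run through countable sets which are dense in $L_2(O)$ and $L_2(S^{m-1}),$ and denote
the resulting functions by $k_1,k_2,\ldots$

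\begin{lemma}\label{L: boundary values}
For a.e.\ $\lambda\in\Lambda$ each $k_j(z)$ has a non-tangential norm limit $k_j(\lambda+i0),$ and this limit
belongs to $\ran Z_b(\lambda)^*.$
\end{lemma}
\begin{proof}
We drop the index $j.$ For $a\in C_c^\infty(\Lambda)$ the function $\psi_a=\int a(\lambda)\phi(\lambda)\,d\lambda$
belongs to $\clD,$ and $e^{itH_0}\psi_a=\int a(\lambda)e^{it\lambda}\phi(\lambda)\,d\lambda.$ For $0<\eps<1$ we have
\[
  \int a(\lambda)R_{\lambda+i\eps}B\phi(\lambda+i\eps)\,d\lambda
  =i\int_0^\infty e^{-itH}e^{-\eps t}\Big(\int a(\lambda)e^{it\lambda}B\phi(\lambda+i\eps)\,d\lambda\Big)dt.
\]
The inner integral is $O((1+t)^{-2})$ uniformly in $\eps.$ By dominated convergence and \eqref{F: Cook},
\[
  \lim_{\eps\to0^+}\int a(\lambda)k(\lambda+i\eps)\,d\lambda=FW_-\psi_a.
\]
Let $\Lambda'$ be an open interval with closure in $\Lambda,$ and let $a_0\in C_c^\infty(\Lambda)$ be equal to $1$
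on~$\Lambda'.$ The vector $W_-\psi_{a_0}$ is represented by a square integrable function
$\gamma(\lambda)\in\ran P_b(\lambda).$ For $a\in C_c^\infty(\Lambda')$ we have $W_-\psi_a=a(H)W_-\psi_{a_0},$ and so
\[
  FW_-\psi_a=\int a(\lambda)\beta(\lambda)\,d\lambda,\qquad\beta(\lambda):=Z_b(\lambda)^*\gamma(\lambda).
\]
Thus the boundary value of $k$ on $\Lambda',$ in the sense of distributions, is the Bochner integrable
function~$\beta.$

Put $c(z)=(2\pi i)^{-1}\int_{\Lambda'}\beta(\lambda)(\lambda-z)^{-1}\,d\lambda.$ Consider the function which equals
$k-c$ above the real axis and $-c$ below it. It is $O(|\Im z|^{-1})$ and has the same distributional boundary
value on $\Lambda'$ from both sides. Hence it extends holomorphically across $\Lambda'$
(apply \cite[Section~3.1]{Hor90} to its components). Consequently
$k(z)=c(z)-c(\bar z)+O(\Im z)$ near each point of $\Lambda'.$ Since $c(z)-c(\bar z)$ is the Poisson integral of
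$\beta$ over $\Lambda',$ the claim follows from Fatou's theorem.
\end{proof}

\begin{lemma}\label{L: complex energies}
Let $\Re z\in\Lambda$ and $\Im z>0.$ An eigenvector of $JT_z^*$ with a non-zero eigenvalue cannot be orthogonal to
all the vectors $k_j(z).$
\end{lemma}
\begin{proof}
\emph{Case} (C). Let $JT_z^*g=\sigma g$ with $\sigma\neq0$ and $g\neq 0,$ and suppose that $g\perp k_j(z)$ for all $j.$
Put $w=R_{\bar z}F^*g.$ Then $JFw=\sigma g,$ so $w\neq0$ and
\begin{equation}\label{F: equation for w}
  (-\Delta+V-\sigma^{-1}v-\bar z)w=0.
\end{equation}
By the Combes--Thomas estimate \cite{CT73}, $e^{\delta|x|}w\in L_2$ for some $\delta>0.$ The same is then true of
\[
  f:=(-\Delta-\bar z)w=F^*g-Vw,
\]
and $f$ vanishes for $|y|>R.$ Let
\[
  \tilde w(\xi,y)=\int e^{i\xi\cdot x}\,\overline{w(x,y)}\,dx,\qquad
  \tilde f(\xi,y)=\int e^{i\xi\cdot x}\,\overline{f(x,y)}\,dx.
\]
These are real-analytic functions of $\xi\in\mbR^\nu$ with values in $L_2(\mbR^m),$ and for $\xi\in O$ they satisfy
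$(-\Delta_y-\kappa^2)\tilde w=\tilde f,$ where $\Im\kappa>0.$

By the definition of $k$ we have $\scal{g,k(z)}=\int\bar f\,\phi(z)\,dx\,dy.$ Our assumption therefore means that
\[
  \int\tilde f(\xi,y)e^{i\kappa\theta\cdot y}\,dy=0\qquad\text{for all }\xi\in O,\ \theta\in S^{m-1}.
\]
Now $\tilde w(\xi,\cdot)=G_\kappa*\tilde f(\xi,\cdot),$ where $G_\kappa$ is the decaying fundamental solution of
$-\Delta_y-\kappa^2.$ Let $|y|>R.$ By the addition theorem for Hankel functions, on the ball $|y'|\leq R$ the function
$y'\mapsto G_\kappa(y-y')$ is a uniformly convergent sum of functions of the form
$\int e^{i\kappa\theta\cdot y'}Y(\theta)\,d\theta.$ (For $m=1$ it is a multiple of $e^{\pm i\kappa y'}.$)
Hence $\tilde w(\xi,y)=0$ for $\xi\in O$ and $|y|>R.$
By analyticity this holds for all $\xi,$ so $w$ vanishes on the open set $\{|y|>R\}.$
The coefficients of \eqref{F: equation for w} are bounded, and the unique continuation theorem
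\cite[Theorem~XIII.63]{RS78} gives $w=0.$ This is a contradiction.

\emph{Case} (L). We must show that $k_j(z)\neq0$ for some $j.$ Let $w=R_z\delta,$ where $\delta$ is the unit vector at
the origin, and let $\tilde w(\xi,y)=\sum_xe^{i\xi\cdot x}w(x,y).$ By the Combes--Thomas estimate $\tilde w$ is
real-analytic in $\xi.$ Let $\xi\in O.$ For $y\geq1$ we have
$\tilde w(\xi,y+1)+\tilde w(\xi,y-1)=2\cos\kappa\;\tilde w(\xi,y).$ Square summability gives
$\tilde w(\xi,1)=\zeta\tilde w(\xi,0),$ where $\zeta+\zeta^{-1}=2\cos\kappa$ and $|\zeta|<1.$
The function $B\phi$ equals $\phi(\cdot,1)$ on the layer $y=0,$ equals $-\phi(\cdot,0)$ on the layer $y=1,$ and is zero elsewhere.
Since $F\clI=0$ and the kernel of $R_z$ is symmetric,
\[
  k(z)=-\int_O\big(\tilde w(\xi,0)\sin2\kappa-\tilde w(\xi,1)\sin\kappa\big)\chi\,d\xi
      =-\int_O\zeta^{-1}\sin\kappa\;\tilde w(\xi,0)\chi\,d\xi.
\]
Here $\sin\kappa\neq0.$ If all $k_j(z)$ vanished, then $\tilde w(\cdot,0)$ would vanish on $O$ and hence
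everywhere. This would give $\scal{\delta,R_z\delta}=0,$ which is impossible for $\Im z>0.$
\end{proof}

The next proposition says that every coupling resonance radiates into the bulk.

\begin{prop}\label{P: radiation}
For a.e.\ $\lambda\in\Sigma$ the following holds. If $g$ is an eigenvector of $JT_{\lambda+i0}^*$ with a non-zero
eigenvalue, then $Z_b(\lambda)g\neq0.$
\end{prop}
\begin{proof}
It is enough to consider $\lambda$ in a compact subset of an interval $\Lambda$ as above. Put $A(z)=T_zJ.$
Suppose that the claim fails on a set $X$ of positive outer measure. We may assume that the conclusions of
Lemmas~\ref{L: standard}(i) and~\ref{L: boundary values} hold on $X.$ For each $\lambda\in X$ choose
an eigenvector $g_\lambda$ of $A(\lambda+i0)^*,$ with eigenvalue $\sigma_\lambda\neq0,$ such that $Z_b(\lambda)g_\lambda=0.$
By Lemma~\ref{L: boundary values}, $g_\lambda\perp k_j(\lambda+i0)$ for all $j.$ As $g_\lambda$ is an eigenvector, it follows that
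\begin{equation}\label{F: orthogonality}
  g_\lambda\perp A(\lambda+i0)^l\,k_j(\lambda+i0)\qquad\text{for all }l\geq0\text{ and all }j.
\end{equation}

For each $\lambda\in X$ there is a circle $\Gamma,$ with rational centre and radius, which encloses $\bar\sigma_\lambda,$
has $0$ in its exterior, and avoids the spectrum of $A(\lambda+i0).$ There is also a rational $h>0$ such that $\Gamma$ avoids the spectrum of
$A(x+iy)$ whenever $|x-\lambda|<y<h,$ and such that $(\lambda-h,\lambda+h)\subset\Lambda.$
Passing to a subset of positive outer measure, we may assume that $\Gamma$ and $h$ are the same for all $\lambda\in X$ and that
$X$ has diameter less than~$h.$ Then
\[
  \mathcal U=\{x+iy:\ \dist(x,X)<y<h\}
\]
is a Jordan domain with rectifiable boundary. On $\mathcal U$ the Riesz projection
\[
  P(z)=\frac1{2\pi i}\oint_\Gamma(\sigma-A(z))^{-1}\,d\sigma
\]
is holomorphic and has constant finite rank $N.$ At each $\lambda\in X$ it has a non-tangential norm limit $P(\lambda+i0).$
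This limit also has rank $N,$ and $P(\lambda+i0)^*g_\lambda=g_\lambda.$ In particular $N\geq1.$

Fix $z_0\in\mathcal U.$ We claim that the vectors $P(z_0)A(z_0)^lk_j(z_0)$ span $\ran P(z_0).$ If they did not, their annihilator in
$\ran P(z_0)^*$ would be a non-zero finite-dimensional subspace invariant under $A(z_0)^*.$ It would contain an eigenvector of
$A(z_0)^*$ with a non-zero eigenvalue, orthogonal to all $k_j(z_0).$ This contradicts Lemma~\ref{L: complex energies}.
So among the functions $P(z)A(z)^lk_j(z)$ we can choose $N,$ say $p_1(z),\ldots,p_N(z),$ which are linearly independent at $z_0.$
The function
\[
  d(z)=\det\big(\scal{p_i(z_0),p_j(z)}\big)_{i,j=1}^N
\]
is holomorphic on $\mathcal U,$ and $d(z_0)\neq0.$

Let $\lambda\in X.$ By \eqref{F: orthogonality} the vectors $p_j(\lambda+i0)$ are orthogonal to $g_\lambda.$ They cannot span
$\ran P(\lambda+i0),$ because $P(\lambda+i0)^*g_\lambda\neq0.$ Hence they are linearly dependent, and $d(\lambda+i0)=0.$
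At almost every point of $\overline X$ the boundary of $\mathcal U$ has a horizontal tangent, and there non-tangential approach
in $\mathcal U$ is the same as in the half-plane. Thus $d$ has non-tangential limit zero on a subset of $\partial\mathcal U$ of positive
length. By the Luzin--Privalov theorem for domains with rectifiable boundary \cite[Chapter~6]{Pom92}, $d\equiv0.$
This is a contradiction.
\end{proof}

\begin{cor}\label{C: no real}
For a.e.\ $\lambda\in\Sigma$ the operator $1+rT_{\lambda+i0}J$ is invertible for all real~$r.$ In other words there are no
real resonance points, and both sides of \eqref{F: AD} vanish a.e.\ on $\Sigma.$
\end{cor}
\begin{proof}
Write $T=T_{\lambda+i0}.$ If $1+rTJ$ is not invertible, then $r\neq0$ and by the Fredholm alternative
$g=-rJT^*g$ for some $g\neq0.$ Then $\scal{T^*g,g}=-r\scal{T^*g,JT^*g}$ is real. Hence
$\pi\|Z(\lambda)g\|^2=\scal{g,\Im T\,g}=0,$ which contradicts Proposition~\ref{P: radiation}.
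\end{proof}

To pass from eigenvectors to arbitrary vectors we need the following theorem of M.\,G.\,Krein
\cite[Chapter~IV, \S10]{GK69}. Let $A$ be a compact operator without non-zero eigenvalues, and suppose that $\Im A$ is
non-negative and of trace class. If $n_+(s)$ is the number of eigenvalues of $\Re A$ greater than $1/s,$ then
\begin{equation}\label{F: Krein}
  \lim_{s\to\infty}\frac{n_+(s)}s=\frac1\pi\Tr\Im A.
\end{equation}

\begin{prop}\label{P: observability}
Suppose that $F^*JF=F^*F.$ For a.e.\ $\lambda\in\Sigma,$ if
$Z_s(\lambda)T_{\lambda+i0}^lZ_b(\lambda)^*=0$ for all $l\geq0,$ then $Z_s(\lambda)=0.$
\end{prop}
\begin{proof}
We omit $\lambda$ and write $T=T_{\lambda+i0}.$ The subspace
\[
  \clN=\{g\in\clK:\ Z_b(T^*)^lg=0\ \text{for all }l\geq0\}
\]
is closed and invariant under $T^*.$ By the hypothesis it contains $\ran Z_s^*.$
Let $A$ be the restriction of $-T^*$ to $\clN.$ Since $JT^*=T^*,$ Proposition~\ref{P: radiation} shows that $A$ has no non-zero eigenvalues.
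The operator $\Im A$ is the compression of $\Im T=\pi Z^*Z$ to $\clN,$ so it is non-negative and of trace class.
The operator $\Re A$ is the compression of $-\Re T.$ By Lemma~\ref{L: standard}(i) it is bounded above by a
self-adjoint trace class operator. Its positive eigenvalues are therefore summable, and $n_+(s)=o(s).$
Now \eqref{F: Krein} gives $\Im A=0,$ which means that $Z$ vanishes on $\clN.$ In particular $Z_sZ_s^*=0.$
\end{proof}

We return to the random operator $H_\omega.$ From now on $F=\sqrt u$ in case (C), and $F$ is as before in case (L).
In both cases, replacing $\omega_0$ by $\omega_0+r$ replaces $H_\omega$ by $H_\omega+rF^*F.$

\begin{lemma}\label{L: cyclic}
Let $\clL$ be a closed subspace which reduces $H_\omega.$ If $FU_n^*\clL=\{0\}$ for all $n\in\mbZ^\nu,$ then $\clL=\{0\}.$
\end{lemma}
\begin{proof}
Vectors $\psi\in\clL$ of bounded spectral support are dense in $\clL,$ so it suffices to show that they vanish.
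For such $\psi$ all the vectors $H_\omega^l\psi$ belong to $\clL.$ They are annihilated by $V_\omega,$ and so
$H_\omega^l\psi=H_0^l\psi$ for all $l.$

In case (C) it follows that $\|\Delta^l\psi\|\leq C^l\|\psi\|.$ Hence $\hat\psi$ has compact support and $\psi$ is real-analytic.
It vanishes on the set $\{u>0\},$ which has positive measure, so $\psi=0.$

In case (L), if $\psi$ vanishes on the layers $y<l,$ then the restriction of $H_0^l\psi$ to the layer $y=0$ is $\psi(\cdot,l).$
This restriction is zero, and $\psi=0$ by induction on $l.$
\end{proof}

\smallskip
{\it Proof of Theorem~\ref{T: main}.}
(a) Call a configuration $\omega$ \emph{good} if the conclusion of Proposition~\ref{P: equal ranges} holds for it.
Let $\omega^s$ be the configuration obtained from $\omega$ on replacing $\omega_0$ by~$s.$
By the definition of $\rho_\omega,$
\[
  \mbE\,\rho_\omega\{s:\ \omega^s\text{ is not good}\}=\mathbb P\{\omega\text{ is not good}\}=0.
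\]
So almost every $\omega$ is good and has the property that $\omega^s$ is good for $\rho_\omega$-a.e.~$s.$
Fix such an $\omega,$ with $\rho_\omega$ as in the hypothesis, and write $H=H_\omega$ and $H_r=H+rF^*F.$
There is a countable set $\mathcal R\subset\mbR\setminus\{0\}$ such that $\omega^{\omega_0+r}$ is good for all $r\in\mathcal R.$
It can be chosen infinite and bounded in case (C), and non-empty in case~(L).

Let $r\in\mathcal R$ and $\Omega_\pm=W_\pm(H_r,H).$ By the chain rule $W_\pm(H_r,H_0)=\Omega_\pm W_\pm(H,H_0).$
Both configurations are good, and therefore
\[
  \Omega_+P_b\clH=\ran W_+(H_r,H_0)=\ran W_-(H_r,H_0)=\Omega_-P_b\clH.
\]
Thus the scattering operator $\Omega_+^*\Omega_-,$ which is unitary on the a.c.\ subspace of $H,$ maps $P_b\clH$ onto itself and
so commutes with $P_b.$ By \eqref{F: stationary formula}, for a.e.\ $\lambda\in\Sigma,$
\begin{equation}\label{F: off-diagonal}
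  Z_s(\lambda)(1+rT_{\lambda+i0})^{-1}Z_b(\lambda)^*=0\qquad\text{for all }r\in\mathcal R.
\end{equation}
In case (C) the left hand side is a meromorphic function of $r\in\mbC$ whose zeros have a finite accumulation point.
It therefore vanishes identically. Its Taylor coefficients at $r=0$ give
\[
  Z_s(\lambda)T_{\lambda+i0}^lZ_b(\lambda)^*=0\qquad\text{for all }l\geq0.
\]
In case (L) the operator $T_{\lambda+i0}$ is a scalar, and the same equalities follow from \eqref{F: off-diagonal} for a single $r.$
By Proposition~\ref{P: observability}, $Z_s(\lambda)=0$ for a.e.\ $\lambda\in\Sigma.$

This means that almost surely $F$ vanishes on the subspace
\[
  \clL_\omega=E^{(a)}_{H_\omega}(\Sigma)\clH\ominus\ran W_-(H_\omega,H_0),
\]
which reduces $H_\omega.$ Since $U_n^*\clL_\omega=\clL_{\tau_n\omega},$ stationarity shows that almost surely
$FU_n^*\clL_\omega=\{0\}$ for all $n.$ By Lemma~\ref{L: cyclic}, $\clL_\omega=\{0\}.$ Together with
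Proposition~\ref{P: equal ranges} this proves (a).

(b) Fix the values $\omega_n$ for $n\neq0,$ let $H$ be the operator with $\omega_0=0,$ and put $H_r=H+rF^*F.$
By Lemma~\ref{L: standard}(i) and Corollary~\ref{C: no real} there is a Borel set $X\subset\Sigma$ of Lebesgue measure zero, independent of
$r,$ such that
\[
  FR_{\lambda+iy}(H_r)F^*=(1+rT_{\lambda+iy})^{-1}T_{\lambda+iy}
\]
has a norm limit as $y\to0^+$ for all real $r$ and all $\lambda\in\Sigma\setminus X.$
The singular part of a finite measure is carried by the set on which its Poisson integral tends to infinity. Hence
$E^{(s)}_{H_r}(\Sigma\setminus X)F^*=0$ for all $r.$
On the other hand, spectral averaging for the non-negative perturbation $F^*F$ \cite[Section~4]{CH94} shows that for the null set $X$
we have $E_{H_r}(X)F^*=0$ for Lebesgue-a.e.~$r.$ Therefore $FE^{(s)}_{H_r}(\Sigma)=0$ for Lebesgue-a.e.~$r.$

As $\rho_\omega$ is absolutely continuous, Fubini's theorem gives $FE^{(s)}_{H_\omega}(\Sigma)=0$ almost surely. By stationarity,
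almost surely $FU_n^*E^{(s)}_{H_\omega}(\Sigma)=0$ for all $n,$ and Lemma~\ref{L: cyclic} gives $E^{(s)}_{H_\omega}(\Sigma)=0.$
An absolutely continuous distribution has infinite support, so the remaining assertion follows from (a). \qed

\end{document}
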